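\documentclass[10pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\newcommand{\R}{\mathbb R}
\newcommand{\M}{\mathcal M}
\newcommand{\h}{\mathfrak h}
\newcommand{\p}{\mathbf p}
\newcommand{\ty}{\mathsf t}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\PSL}{PSL}
\DeclareMathOperator{\glue}{glue}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{prop}[equation]{Proposition}
\theoremstyle{definition}
\newtheorem{algo}[equation]{Algorithm}

\begin{document}
\title{Sampling Weil--Petersson random surfaces in quasi-linear time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The Weil--Petersson measure is the standard model of a random hyperbolic
surface, but it comes with no evident way of producing a sample. We give an
algorithm that outputs a closed surface of genus $g$ with exactly this law, in
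an expected number $O(g\log g)$ of operations on real numbers. It runs
Mirzakhani's recursion as a random process against an explicit majorant, so that
no volume has to be computed.
\end{abstract}
\maketitle

\section{Introduction}
Random hyperbolic surfaces of large genus have become a central subject in
geometry and spectral theory. Since the work of Guth, Parlier and Young
\cite{GPY} and of Mirzakhani \cite{Mir13}, the reference model has been the
Weil--Petersson measure on the moduli space $\M_g$. Much is now known about its
geodesics and its spectrum (see \cite{HMT} and the survey \cite{Pet}). To
experiment with this model, or to test geometric algorithms on typical inputs,
one has to be able to sample from it.

Combinatorial models such as that of Brooks and Makover \cite{BM} are easy to
simulate, but they have a different law. In genus zero, Budd and Curien
\cite{BC} encode the Weil--Petersson measure by labelled trees. In large genus
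the natural tool is Mirzakhani's recursion \cite{Mir07}, which removes one pair
of pants at a time. Using it directly requires the coefficients of the volume
polynomials, of which there are superpolynomially many. Moreover the recursion
starts from a boundary component, and a closed surface has none. We know of no
published sampler, exact or approximate, that runs in time polynomial in $g$.

We give an exact sampler whose cost is within a logarithm of the size of its
output. In Section~\ref{sec:closed} we prove the following.

\begin{thm}\label{thm:main}
There is a randomised algorithm that, given $g\ge2$, outputs a pants
decomposition and Fenchel--Nielsen coordinates of a closed hyperbolic surface of
genus $g$ whose law is exactly the Weil--Petersson probability measure on
$\M_g$. Its expected number of operations is $O(g\log g)$.
\end{thm}

The main idea is that, once disconnected surfaces are allowed, the recursion
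becomes linear and is very nearly solved by a function of two integers. We turn
this function into a true majorant and use rejection. Rejection is only useful
if the majorant is tight: a relative loss of order $1/r$ when $r$ pairs of pants
remain already costs a power of $g$. In Section~\ref{sec:majorant} we make the
losses summable. This gives the case of surfaces with cusps, which is proved in
Section~\ref{sec:algos}.

\begin{thm}\label{thm:cusps}
For every fixed $n\ge1$, the same holds for the moduli space $\M_{g,n}$ of
surfaces with $n$ cusps.
\end{thm}

For a closed surface we first extract one handle or one pair of pants, using the
decomposition of the unit tangent bundle due to Luo and Tan \cite{LT}. We do not
evaluate the terms of their identity. Instead we sample the extracted piece from
Haar measure on $\PSL_2(\R)^2$.

Several ideas are borrowed. Rejection against a majorant of a recursion is
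Huber's method \cite{Hub}, and our coupling of lengths with exponents is an
intertwining in the sense of Rogers and Pitman \cite{RP}. Recursions for
intersection numbers were compared with random walks by Aggarwal \cite{Agg}, and
the fact that their total weight depends on few parameters is used by Guo, Yang
and Zagier \cite{GYZ}. The function $y$ of Section~\ref{sec:series} is, up to
scaling, the effective potential of Saad, Shenker and Stanford \cite{SSS}.

\subsection*{Notations and conventions}
An \emph{operation} is an arithmetic operation or comparison on real numbers, an
evaluation of $\exp$, $\log$, $\sin$, $\cos$ or $\arctan$, a uniform draw in
$[0,1]$, or a memory access. Integer parts are computed by binary search. This
is the usual model for exact sampling of continuous laws \cite{Dev}. We do not
study rounding errors, and we have not implemented the algorithm.

The letters $c,C$ denote positive absolute constants that may change from line
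to line. We write $A\lesssim B$ for $A\le CB$, and $A\asymp B$ if also
$B\lesssim A$. Finitely many of these constants are built into the algorithms.
The sum of the entries of a tuple $m$ is $|m|$, and the mass of a measure $\rho$
is $|\rho|$. Surfaces are oriented, and $\h$ is the hyperbolic plane.

\section{Preliminaries}
\subsection{Moduli spaces}
For $r\ge0$ and $L\in[0,\infty)^n$, let $\M_r(L)$ be the space of possibly
disconnected hyperbolic surfaces of Euler characteristic $-r$, with no closed
component, and with geodesic boundary components $\partial_1,\dots,\partial_n$
of lengths $L_1,\dots,L_n$. Length zero means a cusp. For $r=n=0$ this space
consists of the empty surface.

Let $\nu_{r,L}$ be the Weil--Petersson measure on $\M_r(L)$, and $\nu_g$ the one
on $\M_g$, both in the orbifold sense. By Wolpert's formula \cite{Wol} they are
given by $\prod d\ell\,d\tau$ in any Fenchel--Nielsen coordinates. Mirzakhani
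and Zograf \cite[Theorem 1.2]{MZ} proved that the volume of $\M_{g,n}$ satisfies
\begin{equation}\label{eq:MZ}
V_{g,n}\asymp(2g-3+n)!\,(4\pi^2)^{2g-3+n}g^{-1/2},
\end{equation}
with constants depending only on $n\ge0$.

\subsection{Mirzakhani's recursion}
Put $F(x)=1/(1+e^{x/2})$. For $\alpha,\beta\ge0$ define the elementary function
\[
K_{\alpha,\beta}(x)=2\,\mathbb E\,F(x-t),\qquad t=\pm\beta+\alpha t',
\]
where the sign and $t'\in[-1,1]$ are uniform and independent. The
McShane--Mirzakhani identity (\cite{Mir07}, and \cite{TWZ} if there are cusps)
states that on a connected surface other than a pair of pants,
\begin{equation}\label{eq:mcshane}
\sum_{\{\gamma,\gamma'\}}K_{L_1,0}\big(\ell(\gamma)+\ell(\gamma')\big)
+\sum_{j\ge2}\sum_\gamma K_{L_1,L_j}\big(\ell(\gamma)\big)=1.
\end{equation}
The first sum is over interior geodesics bounding a pair of pants with
$\partial_1$, where $\gamma=\gamma'$ occurs only on a one-holed torus. The
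second is over those bounding a pair of pants with $\partial_1$ and
$\partial_j$.

There are thus four \emph{types} $\ty$ of pairs of pants adjacent to
$\partial_1$. To each we attach a measure $A_\ty$ on the lengths of the interior
cuffs.
\begin{itemize}
\item \emph{Merge with $j$}: the cuffs are $\partial_1$, $\partial_j$ and a
curve of length $x$. Here $A_\ty=K_{L_1,L_j}(x)\,x\,dx$.
\item \emph{Split}: the cuffs are $\partial_1$ and two curves of lengths $x,x'$.
Here $A_\ty=\frac12K_{L_1,0}(x+x')\,xx'\,dx\,dx'$.
\item \emph{Torus}: the cuffs are $\partial_1$ and the two sides of a curve of
length $x$. Here $A_\ty=\frac12K_{L_1,0}(2x)\,x\,dx$.
\item \emph{Pants with $\{i,j\}$}: the cuffs are
$\partial_1,\partial_i,\partial_j$. Here $A_\ty$ is a unit mass.
\end{itemize}
Let $L'$ list the boundary lengths after the pair of pants is removed, new ones
first. Let $\glue_\ty$ denote putting it back with independent uniform twists.
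Multiplying $\nu_{r,L}$ by \eqref{eq:mcshane} and unfolding the sums as in
\cite{Mir07} gives, for $r,n\ge1$,
\begin{equation}\label{eq:rec}
\nu_{r,L}=\sum_\ty\int\glue_\ty(\nu_{r-1,L'})\,dA_\ty .
\end{equation}
The factors $x,x'$ are the ranges of the twists, and $\frac12$ accounts for
ordering two cuffs. Separating and non-separating splits form a single term,
because disconnected surfaces are allowed.

\subsection{Moves}
For odd $p\ge1$ put $f_p(x)=(x/2)^{p-1}/p!$. For a tuple $m$ of odd positive
integers put $f_m(L)=\prod_if_{m_i}(L_i)$. Define $b_k$ by
$\pi w/\sin\pi w=\sum b_kw^{2k}$, so that $b_0=1$, $b_1=\pi^2/6$ and
$1\le b_k\le2$.

Let $k\ge0$ and $s=m_1+2k-3$, an even integer $\ge-2$. A \emph{move of index
$k$} from $m$ deletes $m_1$ and then does one of the following. New entries are
placed first, and each move has a \emph{weight} $\omega$.
\begin{itemize}
\item Merge with $j$: replace $m_j$ by $m_j+s$, if this is positive. The weight
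is $m_j$.
\item Split: insert an ordered pair $(p,q)$ of odd positive integers with
$p+q=s$. The weight is $2$.
\item Torus: do nothing else. This requires $s=0$, and the weight is $1/8$.
\item Pants with $\{i,j\}$: delete $m_i$ and $m_j$. This requires $s=-2$ and
$m_i=m_j=1$, and the weight is $1/4$.
\end{itemize}
If $M=|m|$, the resulting tuple $m'$ always has sum
\[M'=M+2k-3 .\]
The next lemma is Mirzakhani's recursion for the coefficients (compare
\cite[Section 2]{MZ}).

\begin{lem}\label{lem:moves}
For each type $\ty$ and each tuple $m'$,
\[\int f_{m'}(L')\,dA_\ty=\sum4b_k\,\omega\,f_m(L),\]
where the sum is over the pairs $(m,k)$ for which a move of type $\ty$ and index
$k$ leads from $m$ to $m'$.
\end{lem}
\begin{proof}
For odd $p$ one has \cite{Mir07}
\[
\int_0^\infty\big(F(x-t)+F(x+t)\big)\frac{(x/2)^p}{p!}\,dx
=2\sum_{2k\le p+1}b_k\frac{(t/2)^{p+1-2k}}{(p+1-2k)!}.
\]
Averaging over the symmetric variable $t=\pm\beta+\alpha t'$ gives
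\[
\int_0^\infty K_{\alpha,\beta}(x)\,xf_p(x)\,dx
=\sum_{m_1+m_2+2k-3=p}4b_k\,m_2\,f_{m_1}(\alpha)f_{m_2}(\beta).
\]
This is the case of a merge. A split follows with $\beta=0$, since the
convolution of $xf_p$ and $xf_q$ is $4xf_{p+q+1}$. The torus follows with
$\beta=0$, $p=1$ and the substitution $x\mapsto x/2$. The last case holds
because $f_1=1$.
\end{proof}

\subsection{Rejection}\label{sec:rej}
A procedure \emph{draws} a measure $\rho$ \emph{at price} $P$ if it either fails
or returns a point, and returns a point of any set $B$ with probability
$\rho(B)/P$. Repeating it until it succeeds gives an exact sample of
$\rho/|\rho|$. By Wald's identity, the expected cost is $P/|\rho|$ times that of
one attempt.

An acceptance probability need not be known exactly. Suppose it can be
approximated within $2^{-j}$ in $O(j^2+\log g)$ operations. We increase $j$
until its comparison with a uniform variable is decided. Stage $j$ is reached
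with probability $O(2^{-j})$, so the expected cost is $O(\log g)$.

Gamma and beta variables with parameters at least $1$ can be sampled in $O(1)$
expected operations \cite[Chapter IX]{Dev}. The numbers $b_k$ with $k=O(g)$ can
be tabulated in $O(g\log g)$ operations by fast inversion of power series.

\section{A tight majorant}\label{sec:majorant}
When $s\ge2$, the moves of index $k$ have total weight
$s+\sum_{j\ge2}m_j=M'$, which does not depend on the shape of $m$. We first deal
with the exceptions, and then with the resulting problem in the two variables
$r$ and $M$.

\subsection{Small entries}
The exceptions only occur when $m_1\le3$. Define
\[
Z(m)=2\,\#\{i:m_i=1\}+\#\{i:m_i=3\},\qquad
h_\varepsilon(Z)=\exp\Big(\frac14\int_0^Z\log(1+\varepsilon t)\,dt\Big).
\]
For a constant $\kappa>0$ and a non-empty tuple $m$, put
$H(m)=h_{\varepsilon}(Z(m))$ with $\varepsilon=|m|^{-\kappa}$. Then $H\ge1$, and
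$H$ is bounded on tuples of bounded length.

\begin{lem}\label{lem:potential}
There are constants $0<\kappa\le1/7$ and $C_0$ with the following property. Put
$\Lambda(x)=x+C_0x^{-\kappa}$. For all $m$ and $k$ with $M'\ge1$,
\[\sum_{\text{moves of index }k}\omega\,H(m')\le\Lambda(M')\,H(m).\]
\end{lem}
\begin{proof}
Since $M\le M'+3$, bounded values of $M'$ give finitely many cases, which are
covered by enlarging $C_0$. So assume that $M'$ is large in terms of $\kappa$.
Put $\varepsilon=M'^{-\kappa}$, $h=h_\varepsilon$, $Z=Z(m)$, $Z'=Z(m')$ and
$\mu=\min(\varepsilon Z,1)$. We have $Z\le4M'$. From the definition of $h$,
\[
\frac{h(Z-1)}{h(Z)}\le1-c\mu,\qquad
\frac{h(Z+4)}{h(Z)}\le1+\varepsilon(Z+4),\qquad
\frac{h(Z-6)}{h(Z)}\le\min\big(1,(\varepsilon Z)^{-3/2}\big),
\]
whenever the arguments are non-negative. We claim that
\begin{equation}\label{eq:drift}
\Sigma:=\sum\omega\,h(Z')/h(Z)\le M'+C_1\varepsilon-c_1Z\mu ,
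\end{equation}
with constants $c_1,C_1$ independent of $\kappa$.

Suppose $s\ge2$, so that the total weight is $M'$. Merges with an entry $1$ or
$3$ have total weight at least $(Z-2)/2$, and give $Z'\le Z-1$. Splits creating
an entry $1$ or $3$ have total weight at most $8$, and give $Z'\le Z+4$. All
other moves give $Z'\le Z$. Hence
\[\Sigma\le M'+8\varepsilon(Z+4)-\tfrac c2(Z-2)_+\,\mu .\]
If $Z$ exceeds a suitable constant, then $\mu/\varepsilon$ is large, and the
last term is at least twice the second in size. Otherwise both terms, and
$Z\mu$, are $O(\varepsilon)$. This gives \eqref{eq:drift}.

Suppose $s\le0$. Then $m_1\le3$, so $Z\ge1$ and $\mu\ge\varepsilon$. Merges and
the torus move have total weight at most $M'+2$, and give $Z'\le Z-1$. Indeed,
if $s=-2$, deleting $m_1=1$ lowers $Z$ by $2$, and replacing $m_j$ by $m_j-2$
raises it by at most $1$. Pants moves have total weight at most $Z^2$, and give
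$Z'=Z-6$. Hence
\[
\Sigma\le(M'+2)(1-c\mu)+Z^2\min\big(1,(\varepsilon Z)^{-3/2}\big)
\le M'-c\mu M'+C\varepsilon^{-2}\sqrt{M'} .
\]
As $3\kappa<1/2$, the last term is at most $c\varepsilon M'/2$. Since
$M'\ge Z/4$, we again get \eqref{eq:drift}.

It remains to compare $h(Z)$ with $H(m)$. The derivative of
$\log h_\varepsilon(Z)$ with respect to $\log\varepsilon$ lies between $0$ and
$Z\min(\varepsilon Z,1)/4$. Since $M\le M'+3$, it follows that
\[
h(Z)/H(m)\le\exp\big(3\kappa Z\mu/(4M')\big)\le1+2\kappa Z\mu/M'.
\]
Multiplying by \eqref{eq:drift} gives at most
$M'+C_1\varepsilon-(c_1-4\kappa)Z\mu$. Take $\kappa=\min(1/7,c_1/4)$.
\end{proof}

\subsection{A power series}\label{sec:series}
Define $y$ and $E$ by
\[
y(w)=\frac{\sin\pi w-\pi w\cos\pi w}{4\pi^3}=\frac{w^3}{12E(w^2)} .
\]
Then $y'(w)=w\sin(\pi w)/4\pi$, so $y'(1)=0$, and $y(1)=1/4\pi^2$. The product
formula for the Bessel function $J_{3/2}$ gives $E(z)=\prod_j(1-z/z_j)^{-1}$.
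Here the $\pi\sqrt{z_j}$ are the positive roots of $\tan x=x$, and $z_j>2$.

In particular $\log E$ has positive Taylor coefficients. The function
$\psi(z)=zE'(z)/E(z)$ is increasing, $\psi(z)\asymp z$ on $(0,3/2]$, and
$\psi(1)=3/2$. Direct evaluation gives $\psi(3/2)>5/2$ and $E(3/2)<9$.

For real $\xi>0$ write $E(z)^\xi=\sum_da_\xi(d)z^d$, so that $a_\xi(d)>0$.
Comparing coefficients in $(y^{1-\xi})'/y'=(1-\xi)y^{-\xi}$ gives, for $\xi>1$,
\begin{equation}\label{eq:exact}
\sum_{k=0}^db_k\big(3(\xi-1)-2(d-k)\big)a_{\xi-1}(d-k)=3(\xi-1)\,a_\xi(d).
\end{equation}

For $\xi\ge1$ and $1\le d\le5\xi/2$, let $z(\xi,d)\in(0,3/2)$ be a number $z$
with
\[d-\sqrt d/2\le\xi\psi(z)\le d-\sqrt d/4 .\]
It is found by $O(\log2\xi)$ bisections, and satisfies $\xi z\asymp d$. Put
$z(\xi,0)=0$.

\begin{lem}\label{lem:coef}
For all $\xi>0$, $0<z<2$ and $i\ge0$,
\begin{equation}\label{eq:upper}
a_\xi(i)\lesssim E(z)^\xi z^{-i}(\xi z)^{-1/2}.
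\end{equation}
Now let $\xi\ge1$, $0\le d\le5\xi/2$ and $z=z(\xi,d)$. Then:
\begin{enumerate}
\item $a_{\xi+t}(d)\le(1+Ct)\,a_\xi(d)$ for $0\le t\le1$;
\item if $\xi\ge2$, then $a_{\xi-1}(d-k)\lesssim z^ka_\xi(d)$ for $0\le k\le d$;
\item $a_\xi(d)$ can be computed with relative error $2^{-j}$ in
$O(j^2+\log2\xi)$ operations.
\end{enumerate}
\end{lem}
\begin{proof}
Let $\mathsf S$ be a random variable with
$\mathbb P(\mathsf S=i)=a_\xi(i)z^i/E(z)^\xi$. Its characteristic function is
$\chi(\theta)=(E(ze^{\sqrt{-1}\theta})/E(z))^\xi$. Keeping only the linear term
of $\log E$ shows that $|\chi(\theta)|\le e^{-c\xi z\theta^2}$ for
$|\theta|\le\pi$. Fourier inversion gives \eqref{eq:upper}.

The remaining claims are trivial for $d=0$, so let $d\ge1$ and $z=z(\xi,d)$. We
first show that
\begin{equation}\label{eq:lower}
\mathbb P(\mathsf S=d)\gtrsim d^{-1/2}.
\end{equation}
For complex $|t|\le1/4$ we have
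\[
\log\mathbb Ee^{t\mathsf S}=\xi\psi(z)t+Vt^2/2+O(d|t|^3),\qquad V\asymp d.
\]
With the bound on $\chi$, Fourier inversion gives, uniformly as $d\to\infty$,
\[
\sqrt{2\pi V}\,\mathbb P(\mathsf S=d)=e^{-(d-\xi\psi(z))^2/2V}+o(1).
\]
This proves \eqref{eq:lower} for large $d$. For bounded $d$, use
$\mathbb P(\mathsf S=d)\ge e^{-Cd}(c\xi z)^d/d!$.

Claim (2) follows from \eqref{eq:upper} and \eqref{eq:lower}. For (1), note that
$E^t-1$ has non-negative coefficients. By \eqref{eq:upper} and \eqref{eq:lower},
the coefficient of degree $d$ in $E^\xi(E^t-1)$ is therefore at most
$C(E(z)^t-1)a_\xi(d)\lesssim t\,a_\xi(d)$.

For (3), apply \eqref{eq:upper} at $ze^{\pm1/(4\sqrt d)}$ to get
\[\mathbb P(\mathsf S=i)\lesssim d^{-1/2}e^{-|i-d|/(4\sqrt d)}.\]
Take $N=\lceil Cj\sqrt d\rceil$. The average of
$\chi(\theta)e^{-\sqrt{-1}d\theta}$ over the multiples of $2\pi/N$ in
$(-\pi,\pi]$ is $\mathbb P(\mathsf S\equiv d\bmod N)$. For $C$ large, this
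equals $\mathbb P(\mathsf S=d)$ up to a relative error $2^{-j-1}$. By the bound
on $\chi$, dropping the nodes with $|\theta|>Cj/\sqrt d$ adds at most the same
error. There remain $O(j^2)$ nodes. At each of them the power defining $\chi$
uses the principal logarithm of $E$, because $|\log E|\le\log9<\pi$ on the disc
of radius $3/2$.
\end{proof}

\subsection{The majorant}
Let $r\ge1$ and $1\le M\le3r$ with $M\equiv r\bmod2$. Put
\[
d=\frac{3r-M}2,\qquad\zeta_r=r^{-\kappa/8},\qquad
N_r=\big\lceil C_0^{1/\kappa}r^{1/8}\big\rceil .
\]
Then $\Lambda(x)\le x+\zeta_r$ for $x>N_r$. Let $\phi_r(M)=1+r^{-1/2}$ if
$M\le N_r+3$, and $\phi_r(M)=1$ otherwise. For a constant $C_2$ to be chosen,
define
\[
u_r(M)=\Theta_r\,\phi_r(M)\,(r-1)!\,12^r\,a_{r+\zeta_r}(d),\qquad
\Theta_r=\prod_{i=2}^r\big(1+C_2i^{-1-\kappa/8}\big).
\]
For all other $M$ put $u_r(M)=0$. Note that $\Theta_r$ is bounded.

\begin{prop}\label{prop:walk}
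If $C_2$ is large enough, the following hold whenever $u_r(M)>0$.
\begin{enumerate}
\item For $r\ge2$, let $P(k)=4b_k\Lambda(M')u_{r-1}(M')/u_r(M)$ if $M'\ge1$, and
$P(k)=0$ otherwise. Then $|P|\le1$. Given the table of the $b_k$, we can draw
$P$ at price $1$ in $O(\log r)$ expected operations.
\item If $3/4\le w\le1$ and $(1-w)^2r\le1$, then
\[u_r(M)\lesssim u_r^*\,w^M,\qquad u_r^*:=(r-1)!\,(4\pi^2)^rr^{-1/2}.\]
\end{enumerate}
\end{prop}
\begin{proof}
By \eqref{eq:upper} at $z=w^2$ we have
$u_r(M)\lesssim(r-1)!\,y(w)^{-r}w^Mr^{-1/2}$. Since $y'(1)=0$, we have
$y(w)^{-r}\lesssim(4\pi^2)^r$. This proves (2).

For (1), put $\xi=r+\zeta_r$ and $z=z(\xi,d)$. As $d<3\xi/2$, we have $z<1$.
Define
\[
\rho(k)=\frac{b_k\,a_{\xi-1}(d-k)}{3(\xi-1)\,a_\xi(d)},\qquad
W_0(k)=(M'+3\zeta_r)_+\,\rho(k)
\]
for $0\le k\le d$, and let both be zero for $k>d$. Lemma~\ref{lem:coef}(2) gives
$\rho(k)\lesssim z^k/r$. Equation \eqref{eq:exact} says that
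$\sum_k(M'+3\zeta_r)\rho(k)=1$. Only the term $k=0$ can be negative, so
\[|W_0|=1+(3-M-3\zeta_r)_+\,\rho(0).\]
This equals $1$ if $M\ge3$, and is at most $1+C/r$ in any case.

\emph{Domination.} We have $\zeta_{r-1}-\zeta_r\lesssim r^{-1-\kappa/8}$ and
$(\xi-1)/(r-1)\le1+2r^{-1-\kappa/8}$. So Lemma~\ref{lem:coef}(1) gives, for
$M'\ge1$,
\begin{equation}\label{eq:P}
P(k)\le\frac{\Theta_{r-1}}{\Theta_r}\big(1+Cr^{-1-\kappa/8}\big)
\frac{\phi_{r-1}(M')\Lambda(M')\rho(k)}{\phi_r(M)} .
\end{equation}
By the choice of $N_r$,
\[
\phi_{r-1}(M')\Lambda(M')\le M'+3\zeta_r+C\,\mathbf 1_{M'\le N_r}
+Cr^{-1/2}N_r\,\mathbf 1_{M'\le N_r+3}.
\]
The first indicator forces $M\le N_r+3$, and both force $k\le N_r+2$. Let $W_1$
be the uniform measure on $\{0,\dots,N_r+2\}$ of total mass
\[|W_1|=C\big(r^{-7/8}\,\mathbf 1_{M\le N_r+3}+r^{-5/4}\big).\]
Since $\rho(k)\lesssim1/r$, for $C$ large the numerator of the last fraction in
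\eqref{eq:P} is at most $W_0(k)+W_1(k)$. By the choice of $\phi_r$,
\[|W_0|+|W_1|\le\phi_r(M)\big(1+Cr^{-5/4}\big).\]
None of these constants depends on $C_2$. So for $C_2$ large,
\[P\le\frac{W_0+W_1}{|W_0|+|W_1|}.\]

\emph{Sampling.} We sample $k$ from the probability measure on the right, and
accept it with the ratio of the two sides. This requires sampling from
$W_0/|W_0|$. We have $W_0(k)\lesssim(M+2k)z^k/r$. Since $M+2d=3r$,
\[
r(1-z)\gtrsim\xi\big(\tfrac32-\psi(z)\big)\ge M/2+\sqrt d/4\gtrsim M+\sqrt r .
\]
Hence $\sum_k(M+2k)z^k/r\lesssim1$, while $|W_0|\ge1$. So rejection from the law
proportional to $(M+2k)z^k$ takes $O(1)$ trials. That law is a mixture of a
geometric and a shifted negative binomial law.

Each probability used here is obtained from a bounded number of coefficients
$a_\bullet(\cdot)$ by products, quotients and sums of non-negative terms.
Lemma~\ref{lem:coef}(3) and Section~\ref{sec:rej} give the stated cost.
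\end{proof}

The majorant is
\[U_r(m)=u_r(|m|)\,H(m)\qquad(r\ge1,\ m\ne\emptyset).\]
We also put $U_0(\emptyset)=1$, and $U_r(m)=0$ in all remaining cases.

\section{Algorithms}\label{sec:algos}
\subsection{Sampling a length}
\begin{lem}\label{lem:length}
Let $\alpha,\beta\ge0$, $p\ge1$ and $R=\alpha+\beta+8p$. The law on $(0,\infty)$
with density proportional to $x^pK_{\alpha,\beta}(x)$ has mean at most $R+8$. It
can be sampled in $O(\log R)$ expected operations.
\end{lem}
\begin{proof}
The logarithmic derivative of $F$ lies in $[-1/2,0]$, and is at most $-1/4$ on
$[0,\infty)$. So that of the density is at most $-1/8$ beyond $R$, which bounds
the mean.

Let $K^+$ be defined like $K=K_{\alpha,\beta}$, with the sign of $\beta$ fixed
to be positive. Then $K^+/2\le K\le K^+$, so it suffices to sample from
$G(x)=x^pK^+(x)$. This function is log-concave, its mode lies in $[2p,R]$, and
$|(\log G)'|\le1$ on $[p,\infty)$. Find by bisection a point $x_0$ within $1/2$
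of the mode, and let $i_0$ be minimal with $2^{i_0}\ge R$. Extend $G$ by zero to
negative arguments. Then $G(x)$ is at most
\begin{itemize}
\item $eG(x_0)$ when $|x-x_0|\le1$;
\item $G(x_0\pm2^i)$ when $2^i<\pm(x-x_0)\le2^{i+1}$, for $0\le i<i_0$;
\item $G(x_0+2^{i_0})\,e^{-(x-x_0-2^{i_0})/8}$ when $x>x_0+2^{i_0}$.
\end{itemize}
We have $G(x_0)\lesssim\int G$, and $\sum_{i\ge1}2^iG(x_0\pm2^i)\le2\int G$ by
monotonicity. So this envelope has mass $O(\int G)$. It has $O(\log R)$ pieces,
and we conclude by rejection.
\end{proof}

\subsection{Removing pairs of pants}
\begin{algo}[Peeling]\label{algo:peel}\leavevmode
\begin{itemize}
\item Input: $r\ge0$, and tuples $L$ and $m$ of equal length with $U_r(m)>0$.
\item Output: a surface in $\M_r(L)$, or failure.
\end{itemize}
\begin{enumerate}
\item If $r=0$, return the empty surface.
\item Choose an index $k$ and a move $m\to m'$ of that index with probability
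$4b_k\,\omega\,U_{r-1}(m')/U_r(m)$. Fail with the remaining probability. Let
$\ty$ be the type of the move.
\item Choose the lengths of the interior cuffs with law proportional to
$f_p(x)A_\ty$ for a merge with new entry $p$, to $f_p(x)f_q(x')A_\ty$ for a
split, and to $A_\ty$ for a torus.
\item Run the algorithm on $(r-1,L',m')$. If it succeeds, apply $\glue_\ty$ to
its output.
\end{enumerate}
\end{algo}

For $r\ge2$, step (2) is performed by drawing $k$ from $P$, and then choosing a
move with probability $\omega H(m')/(\Lambda(M')H(m))$. This is possible by
Proposition~\ref{prop:walk} and Lemma~\ref{lem:potential}. For $r=1$ the tuple
$m$ is $(1)$, $(3)$ or $(1,1,1)$, and exactly one move leads to $\emptyset$. For
that move $4b_k\omega\le1\le U_1(m)$.

Let $Q_{r,L,m}$ be the law of the output, a measure of mass at most $1$.

\begin{prop}\label{prop:peel}
For all $r$ and $L$,
\[\sum_mU_r(m)\,f_m(L)\,Q_{r,L,m}=\nu_{r,L}.\]
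\end{prop}
\begin{proof}
We use induction on $r$. The claim is clear if $r=0$ or if $L$ is empty.
Otherwise, group the terms according to $\ty$ and $m'$. If $U_{r-1}(m')>0$, then
every $m$ with a move to $m'$ has $1\le|m|\le3r$ and $|m|\equiv r\bmod2$, so
$U_r(m)>0$. Therefore the total coefficient of $(\ty,m')$ is
\[
U_{r-1}(m')\sum4b_k\,\omega\,f_m(L)=U_{r-1}(m')\int f_{m'}(L')\,dA_\ty ,
\]
by Lemma~\ref{lem:moves}. The law in step (3) depends only on $\ty$, $m'$ and
$L$, and multiplying it by this integral gives $f_{m'}(L')A_\ty$. The left side
is thus
\[
\sum_\ty\int\glue_\ty\Big(\sum_{m'}U_{r-1}(m')f_{m'}(L')Q_{r-1,L',m'}\Big)dA_\ty .
\]
This equals $\nu_{r,L}$ by induction and \eqref{eq:rec}.
\end{proof}

\subsection{Complexity analysis}
\begin{prop}\label{prop:cost}
For $r\ge1$, Algorithm~\ref{algo:peel} uses $O(r\log(2+r+|L|))$ expected
operations.
\end{prop}
\begin{proof}
There are at most $r$ rounds, and $O(r)$ boundary components are ever created.
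Drawing $k$ costs $O(\log r)$. Given $k$, the value $H(m')$ depends only on
$Z(m')$, so the moves fall into a bounded number of classes on which it is
constant. These are the merges with an entry $1$, $3$, $5$ or at least $7$; the
at most four splits creating an entry $1$ or $3$, taken one by one; the other
splits; the torus move; and the pants moves. We keep the entries in a linked
list, and in four balanced trees with partial sums, according to whether they
are $1$, $3$, $5$ or larger. Choosing a class, choosing a move in it and
updating these structures then cost $O(\log r)$.

Step (3) reduces to Lemma~\ref{lem:length} with an exponent $O(r)$. For a split,
we sample $x+x'$ with exponent $p+q+1$, and $x/(x+x')$ from the beta law with
parameters $(p+1,q+1)$. For a torus, we sample $2x$ with exponent $1$. By the
bound on the mean, each round increases the expected total boundary length by
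$O(r)$. That expectation stays $O(|L|+r^2)$, and Jensen's inequality concludes.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:cusps}]
Take $r=2g-2+n$, $L=(0,\dots,0)$ and $m=(1,\dots,1)$. This is the only $m$ with
$f_m(L)\ne0$. By Proposition~\ref{prop:peel}, Algorithm~\ref{algo:peel} draws
$\nu_{r,L}$ at price $U_r(m)$. Reject the output unless it is connected, in
which case it has genus $g$. By Proposition~\ref{prop:walk}(2) and
\eqref{eq:MZ}, the success probability $V_{g,n}/U_r(m)$ is bounded below in
terms of $n$. Proposition~\ref{prop:cost} gives the cost.
\end{proof}

\section{Closed surfaces}\label{sec:closed}
Throughout this section,
\[r=2g-3,\qquad\eta=\frac1{8\sqrt g},\qquad w=1-2\eta .\]

\subsection{The graph of a tangent vector}
Let $X\in\M_g$ and let $v$ be a unit tangent vector of $X$. Follow the geodesic
of $v$ forward until it first meets itself. Then follow it backward until it
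first meets the part already traced. This is the construction of
\cite[Section 3]{LT}, except that the two ends grow one after the other.

We obtain a segment $\gamma\colon[0,S]\to X$ with $v=\gamma'(t_0)$,
$\gamma(S)=\gamma(S-s_1)$ and $\gamma(0)=\gamma(s_2)$. Let $\theta_1$ be the
angle from $\gamma'(S)$ to $\gamma'(S-s_1)$, and $\theta_2$ the angle from
$\gamma'(s_2)$ to $\gamma'(0)$. For almost every $v$ the construction is well
defined, $0<t_0<S-s_1$, and the parameter $\p=(S,s_1,s_2,\theta_1,\theta_2)$
satisfies
\begin{equation}\label{eq:generic}
0<s_1,s_2<S,\qquad s_1+s_2\ne S,\qquad\theta_1,\theta_2\notin\pi\mathbb Z .
\end{equation}
Indeed, almost every geodesic is dense in both directions and has no triple
point. For the latter, let $\mathbf n\in\R^{2,1}$ be normal to a lift. A triple
point forces $\det(\mathbf n,A\mathbf n,B\mathbf n)=0$ for two distinct
non-trivial deck transformations $A,B$. This cubic is not identically zero,
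since three distinct points of a conic are not collinear.

Any $\p$ satisfying \eqref{eq:generic} defines a metric graph $G_\p$ with two
trivalent vertices and prescribed angles. A thin neighbourhood of $G_\p$ is a
pair of pants or a one-holed torus. Each of its boundary components follows a
closed polygonal \emph{boundary walk} in $G_\p$, which we orient with the
complement of the graph on the left. Each walk has a corner and turns only left.
The total turning of all the walks is $2\pi$, and their total length is $2S$.

Call $\p$ \emph{admissible} if each boundary walk, developed in $\h$, has
hyperbolic holonomy whose axis lies in the open half-plane to the left of each
of its sides. This is tested in $O(1)$ operations.

\begin{lem}\label{lem:spine}
If $\p$ is admissible, then $G_\p$ is a spine of a hyperbolic surface $Y_\p$
with geodesic boundary, of total boundary length at most $2S$.

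For almost every $v$, the parameter of $(X,v)$ is admissible. The surface $X$ is
obtained from $Y_\p$ by gluing at most one pair of its boundary components to
each other, and gluing a surface of $\M_r(L)$ to the others. Here $L$ lists the
lengths of the latter.
\end{lem}
\begin{proof}
If $\p$ is admissible, a developed walk stays on one side of its axis. Every
side projects injectively to the axis, and all of them do so in the same
direction. The strip between the walk and the axis, divided by the holonomy, is
therefore an annulus with one geodesic boundary. Attaching these annuli to
$G_\p$ gives $Y_\p$.

Now cut $X$ along the graph of $v$. Each piece has locally convex boundary. No
piece is a disc, since by Gauss--Bonnet a disc has total turning greater than
$2\pi$. So the universal cover of a piece is a convex subset of $\h$ that
contains the axes of its boundary holonomies. The line through any side supports
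this set. An axis meeting that line would be equal to it, and would be a
boundary component without a corner. Hence $\p$ is admissible.

Each piece is the union of the above annuli and of its convex core. The core is
either a closed geodesic or a surface of negative Euler characteristic. The
first case glues two boundary components of $Y_\p$, and so occurs at most once.
\end{proof}

Conversely, any such gluing, together with any $t_0\in(0,S-s_1)$, gives a pair
$(X,v)$ of genus $g$ with parameter $\p$.

\subsection{Holonomy}
Identify the unit tangent bundle of $\h$ with $\PSL_2(\R)$. The geodesic flow
and the rotations are the right multiplications by
\[
D_t=\begin{pmatrix}e^{t/2}&0\\0&e^{-t/2}\end{pmatrix},\qquad
R_\theta=\begin{pmatrix}\cos\frac\theta2&\sin\frac\theta2\\
-\sin\frac\theta2&\cos\frac\theta2\end{pmatrix}.
\]
In the frame $\gamma'(0)$, the loops $[S-s_1,S]$ and $[0,s_2]$ have holonomies
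\[A=D_SR_{\theta_1}D_{s_1-S},\qquad B=D_{s_2}R_{\theta_2}.\]
Put $c_i=\cos\frac{\theta_i}2$, $\sigma_i=\sin\frac{\theta_i}2$ and
$\Delta=S-\frac{s_1+s_2}2$. The traces $x_1,x_2,x_3$ of $A,B,AB$ are
\begin{equation}\label{eq:traces}
x_i=2c_i\cosh\tfrac{s_i}2\quad(i=1,2),\qquad
x_3=2c_1c_2\cosh\tfrac{s_1+s_2}2-2\sigma_1\sigma_2\cosh\Delta .
\end{equation}
We also have $\tr AB^{-1}=x_1x_2-x_3$ and
\[T:=\tr[A,B]=x_1^2+x_2^2+x_3^2-x_1x_2x_3-2 .\]

Let $l$ be the tuple of boundary lengths of $Y_\p$. We use the standard
description of these surfaces by traces \cite{Gol}. If $Y_\p$ is a pair of
pants, its boundary curves are $A$, $B$ and $AB^\epsilon$ for a sign $\epsilon$
read from the graph. Their traces have absolute values $t_i=2\cosh(l_i/2)$ and
negative product. If $Y_\p$ is a torus, then $T=-2\cosh(l_1/2)$. In both cases
$|T|\lesssim e^{|l|}$, and Fenchel--Nielsen coordinates of $Y_\p$ are computed
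from $\p$ in $O(1)$ operations.

\subsection{The measure}
Put $J=(S-s_1)\,|\sin\theta_1\sin\theta_2|$. Let $\lambda_0=J\,d\p$ on the set
of admissible parameters. On those for which $Y_\p$ is a pair of pants, define
for $i<j$
\[
\lambda_{ij}=\frac{l_i}{(2\sinh(l_i/2))^2}\,\delta(l_i-l_j)\,J\,d\p
=\frac{l_i}{4\sinh(l_i/2)}\,\delta(t_i-t_j)\,J\,d\p .
\]
Let $\lambda$ be the disjoint union of these four measures. On $\lambda_{ij}$,
the boundary components $i$ and $j$ are to be glued to each other. Let $L$ list
the lengths of the boundary components that remain free, and put
\[\Phi(L)=\prod_i\frac{\sinh(L_i/2)}{L_i/2}.\]
We write $\glue_\p$ for the gluing of Lemma~\ref{lem:spine}, with independent
uniform twists.

\begin{prop}\label{prop:haar}
There is an absolute constant $c_*>0$ such that
\[c_*(g-1)\,\nu_g=\int\glue_\p(\nu_{r,L})\,\frac{d\lambda}{\Phi(L)} .\]
\end{prop}
\begin{proof}
Give the space of pairs $(X,v)$ the product of $\nu_g$ and the Liouville measure
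$dv$. Forgetting $v$ gives $8\pi^2(g-1)\nu_g$. Apply Wolpert's formula to a
pants decomposition containing $\partial Y_\p$. The measure becomes the product
of $\nu_{r,L}$, the twist measures along $\partial Y_\p$, and a measure on pairs
$(Y_\p,v)$. The latter is $dl_1\,dl_2\,dl_3\,dv$ for a pair of pants, with an
extra factor $\delta(l_i-l_j)$ if two cuffs are glued. For a torus it is
$dl_1\,d\ell\,d\tau\,dv$, where $\ell,\tau$ are the length and twist along $A$.

The holonomies in the frame $v$ are
\[
A_v=D_{S-t_0}R_{\theta_1}D_{s_1-S+t_0},\qquad
B_v=D_{s_2-t_0}R_{\theta_2}D_{t_0}.
\]
We compute the Haar measure $dA_v\,dB_v$ in two ways. In the coordinates
$D_sR_\theta D_t$, Haar measure is $|\sin\theta|\,ds\,d\theta\,dt$. Hence
\[dA_v\,dB_v=|\sin\theta_1\sin\theta_2|\,d\p\,dt_0 .\]

On the other hand, view $v$ as an element of $\PSL_2(\R)$, and write
$A_v=v^{-1}D_\ell v$ and $B_v=v^{-1}B'v$ with $|B'_{12}|=|B'_{21}|$. In matrix
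entries, Haar measure is a multiple of $dB_{11}\,dB_{22}\,dB_{12}/|B_{12}|$, and
the last factor is the invariant measure along conjugation by the $D_t$. So
Weyl's integration formula gives, for an absolute constant $c'$,
\[dA_v\,dB_v=16c'\sinh^2(\ell/2)\,d\ell\,dB'_{11}\,dB'_{22}\,dv .\]

For a pair of pants, $\ell=l_1$ and
$dx_2\,dx_3=2\sinh(\ell/2)\,dB'_{11}\,dB'_{22}$. The right side becomes
$c'\prod_i\big(2\sinh(l_i/2)\,dl_i\big)\,dv$. For a torus, twisting multiplies
$B'$ by a diagonal matrix, so $B'_{11}=\varrho e^{\tau/2}$ and
$B'_{22}=\varrho e^{-\tau/2}$, up to the sign of $\tau$. Then
\[
dB'_{11}\,dB'_{22}=\varrho\,d\varrho\,d\tau,\qquad
2\cosh(l_1/2)=-T=4(\varrho^2-1)\sinh^2(\ell/2)-2 .
\]
The right side becomes $c'\cdot2\sinh(l_1/2)\,dl_1\,d\ell\,d\tau\,dv$, with the
same constant $c'$.

In both cases the measure on pairs $(Y_\p,v)$ is therefore
\[
\frac{|\sin\theta_1\sin\theta_2|\,d\p\,dt_0}{c'\prod_i2\sinh(l_i/2)},
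\]
times $\delta(l_i-l_j)$ if two cuffs are glued. Integrating over $t_0$ gives the
factor $S-s_1$, and each twist contributes the length of its curve.
\end{proof}

\subsection{Drawing the first piece}
\begin{lem}\label{lem:first}
The measure $e^{-\eta|L|}\lambda$ can be drawn at a price $C\eta^{-4}$ in $O(1)$
expected operations. The output satisfies
$\mathbb E(|L|;\text{success})\lesssim\eta^{-1}$.
\end{lem}
\begin{proof}
Let $Q(\theta)=\alpha+\beta\cos(\theta-\theta_0)$ be a non-zero real function,
and let $\|Q\|$ be the maximum of $|Q|$. Let $\theta',\theta''$ be its zeros. If
it has none, let both be a point where $|Q|$ is minimal. The half-angle formulas
give
\[
|Q(\theta)|\ge\|Q\|\,
\big|\sin\tfrac{\theta-\theta'}2\,\sin\tfrac{\theta-\theta''}2\big| .
\]
Choose one of $\theta',\theta''$ at random and add $\pm\pi\mathsf U^2$, with
$\mathsf U$ uniform in $[0,1]$ and a uniform sign. The density $q_Q$ of the
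result satisfies
\begin{equation}\label{eq:trig}
\big(\|Q\|/|Q(\theta)|\big)^{1/4}\lesssim q_Q(\theta).
\end{equation}

It suffices to draw each part of $\lambda$ at a price $O(\eta^{-4})$. In each
case we bound the density by $CSe^{-\eta S/2}$ times a probability density in
the angles. We then take $S$ from a gamma law with rate $\eta/2$ and shape $3$
or $4$, take the free $s_i$ uniform in $(0,S)$, and use rejection. Since
$|L|\le2S$, this also gives the last claim.

\emph{The measure $\lambda_0$.} Fix $S,s_1,s_2,\theta_1$ and view $T$ as a
function $Q$ of $\theta_2$. By \eqref{eq:traces} it has the form above, and
\[
\|Q\|\ge Q(\pi)=4c_1^2\cosh^2\tfrac{s_1}2+4\sigma_1^2\cosh^2\Delta-2
\ge4|c_1\sigma_1|\cosh\tfrac{s_1}2\cosh\Delta
\ge\tfrac12|\sin\theta_1|\,e^{S/2}.
\]
Here $L=l$ and $\eta\le1/4$. So \eqref{eq:trig} gives
\[
Je^{-\eta|L|}\lesssim S\,|\sin\theta_1|\,|T|^{-\eta}
\lesssim Se^{-\eta S/2}\,q_Q(\theta_2).
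\]
We take $\theta_1$ uniform, and then $\theta_2$ with density $q_Q$.

In the other cases $Y_\p$ is a pair of pants. By \eqref{eq:traces},
\[
|c_i|\le|x_i|e^{-s_i/2},\qquad
|\sigma_1\sigma_2|\,e^\Delta\le|x_3|+|x_1x_2| .
\]
Therefore
\begin{equation}\label{eq:pants}
|c_1c_2\sigma_1\sigma_2|\lesssim e^{|l|-S}.
\end{equation}
Also $e^{-\eta|L|}\,l_i/\sinh(l_i/2)\lesssim e^{-\eta|l|}$ when $l_i=l_j$,
because $\eta\le1/8$.

\emph{The measure $\lambda_{12}$.} Given $S,s_2,\theta_1,\theta_2$, the equation
$t_1=t_2$ has at most one solution $s_1>0$, which is explicit. Since
$|c_1|\cosh(s_1/2)>1$, at this solution
\[\partial_{s_1}(t_1-t_2)=|c_1|\sinh(s_1/2)\ge|\sigma_1| .\]
By \eqref{eq:pants}, the density in the four free variables is at most
\[
CS\,|c_1c_2\sigma_2|\,e^{-\eta|l|}
\le CS\,|c_1c_2\sigma_2|^\eta e^{-\eta|l|}
\lesssim Se^{-\eta S}|\sigma_1|^{-1/2}.
\]
We take $\theta_2$ uniform, and use \eqref{eq:trig} with $Q=1-\cos\theta$ for
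$\theta_1$.

\emph{The measure $\lambda_{13}$.} Treat the two values of $\epsilon$
separately. Put $N=1+\operatorname{sgn}(x_2)B^\epsilon$, so that
$\det N=2+|x_2|\ge4$. The three boundary traces have negative product, so
\[
\pm(t_1-t_3)=\tr(AN)=\tr(R_{\theta_1}N')
=(N'_{11}+N'_{22})\,c_1+(N'_{21}-N'_{12})\,\sigma_1 ,
\]
where $N'=D_{s_1-S}ND_S$. The squares of the two coefficients sum to at least
$4\det N'\ge16$. So, given $S,s_1,s_2,\theta_2$, the right side vanishes for
exactly one $\theta_1$ modulo $2\pi$. That value is explicit, and the derivative
there has absolute value at least $2$. By \eqref{eq:pants}, the density in the
four free variables is at most $CJe^{-\eta|l|}\lesssim Se^{-\eta S}$. We take
$\theta_2$ uniform.

\emph{The measure $\lambda_{23}$.} Since $\tr AB^\epsilon=\tr BA^\epsilon$, the
same argument applies with $A$ and $B$ exchanged.
\end{proof}

\subsection{The sampler}
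\begin{algo}[One attempt at a closed surface]\label{algo:closed}\leavevmode
\begin{itemize}
\item Input: $g\ge2$.
\item Output: a surface in $\M_g$, or failure.
\end{itemize}
\begin{enumerate}
\item Draw $\p$, with its gluing pattern, from $e^{-\eta|L|}\lambda$ by
Lemma~\ref{lem:first}.
\item Choose a tuple $m$ of odd integers in $[1,3r]$ with probability
$e^{\eta|L|}w^{|m|}f_m(L)/\Phi(L)$. Fail with the remaining probability.
\item Continue with probability $U_r(m)/(C_3\,u_r^*\,w^{|m|})$, and fail
otherwise.
\item Run Algorithm~\ref{algo:peel} on $(r,L,m)$. If it succeeds, apply
$\glue_\p$ to its output.
\end{enumerate}
\end{algo}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The entries of $m$ in step (2) are chosen independently, in $O(g)$ operations.
Their probabilities sum to at most $1$, because
\[
\sum_{p\text{ odd}}w^pf_p(x)=\frac{\sinh(wx/2)}{x/2}
\le e^{-\eta x}\,\frac{\sinh(x/2)}{x/2}.
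\]
The tuple $m$ has at most three entries, so $H(m)$ is bounded. By
Proposition~\ref{prop:walk}(2), step (3) is well defined for a large enough
constant $C_3$.

Multiplying the probabilities of the four steps, the law of the output is
\[
\frac1{CC_3\,\eta^{-4}u_r^*}
\int\glue_\p\Big(\sum_mU_r(m)f_m(L)Q_{r,L,m}\Big)\frac{d\lambda}{\Phi(L)} .
\]
By Propositions~\ref{prop:peel} and~\ref{prop:haar}, the integral is
$c_*(g-1)\nu_g$. So Algorithm~\ref{algo:closed} draws $\nu_g$ at a price
\[
P\asymp\eta^{-4}u_r^*/g\asymp g\,(2g-4)!\,(4\pi^2)^{2g-3}g^{-1/2}\asymp V_{g,0},
\]
where the last estimate is \eqref{eq:MZ}. An attempt therefore succeeds with
probability bounded below by an absolute constant, and a successful attempt has
exactly the law $\nu_g/V_{g,0}$.

By Lemma~\ref{lem:first}, Proposition~\ref{prop:cost} and Jensen's inequality,
one attempt costs $O(g\log g)$ expected operations. Repeating
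Algorithm~\ref{algo:closed} until it succeeds proves the theorem.
\end{proof}

\end{document}
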